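\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\cc{\mathbb C}
\def\rr{\mathbb R}
\def\zz{\mathbb Z}
\def\nn{\mathcal N}
\def\oo{\mathcal O}
\def\G{\Gamma}
\def\de{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\Gal}{Gal}

\title{On periodic rays in planar billiards with refraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two-term spectral asymptotics in elasticity and in transmission problems are known under the hypothesis that the periodic trajectories of a \emph{branching} billiard have measure zero. We prove this extension of Ivrii's conjecture in the plane, for all periods and all refractive indices. The mirrors are arbitrary smooth curves. The refracting curves are arbitrary smooth curves with almost everywhere non-zero curvature. We deduce the two-term Weyl law in planar isotropic elasticity, for every material and every body bounded by such curves, in particular for every real-analytic body. The underlying result is that finitely many mirrors and curved refracting arcs never form a sharp real image of a non-algebraic curve.
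\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result: Ivrii's conjecture for planar branching billiards}

V.~Ivrii \cite{ivrii} obtained the second term in Weyl's law for the Laplacian assuming that the periodic billiard trajectories form a null set. He conjectured that every smooth Euclidean domain has this property. Period three was settled in \cite{rychlik,stojanov,vorobets}, and period four in the plane in \cite{gk}. A.~Glutsyuk introduced the complex version of the problem and classified the complex billiards with an open set of quadrilateral orbits \cite{alg,anal}. The planar conjecture for all periods is the subject of the recent preprint \cite{plane}.

All these works concern waves with one speed. In an elastic body or a composite medium there are several speeds, and a ray splits whenever it meets a boundary. The two-term asymptotics then requires non-periodicity of \emph{all branches} \cite{saf,vas,sv,cflv}. We prove this property in the plane for curved boundaries.

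\begin{definition}
A \emph{ray} is a broken line $x_0x_1\dots x_k$ in $\rr^2$ with the following data. Each edge $x_jx_{j+1}$ carries an \emph{index} $n_j>0$. Each inner vertex $x_j$ lies on a smooth curve $\G_j$ transverse to both adjacent edges, and Snell's law holds:
$$n_{j-1}\cos\theta_j^-=n_j\cos\theta_j^+.$$
Here $\theta_j^-$, $\theta_j^+$ are the angles from the oriented tangent of $\G_j$ to the incoming and outgoing edges. If $n_{j-1}=n_j$, we require $\theta_j^+=-\theta_j^-$ and call the vertex a \emph{reflection}. Otherwise we call it a \emph{refraction} and allow both signs of $\theta_j^+$, which covers transmission as well as reflection with change of mode. A \emph{periodic ray} is a closed polygon satisfying these conditions at every vertex.
\end{definition}

\begin{theorem}\label{main}
Fix countably many $C^\infty$ arcs in the plane and countably many indices. Consider the periodic rays with these arcs and indices that have no refraction at a point where the curvature vanishes to infinite order. The lines containing their edges form a set of measure zero.
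\end{theorem}

\begin{theorem}\label{weyl}
Let $\Omega\subset\rr^2$ be a bounded domain with $C^\infty$ boundary whose curvature is non-zero almost everywhere; for example, any bounded domain with real-analytic boundary. Let $\mu>0$, $\lambda+\mu>0$. The eigenvalue counting function of the operator $-\mu\Delta-(\lambda+\mu)\nabla\operatorname{div}$, with Dirichlet or free boundary condition, satisfies
$$N(\Lambda)=\frac{|\Omega|}{4\pi}\Bigl(\frac1\mu+\frac1{\lambda+2\mu}\Bigr)\Lambda+b\,|\de\Omega|\sqrt\Lambda+o(\sqrt\Lambda).$$
The constant $b$, computed in \cite{sv,cflv}, depends only on $\lambda$, $\mu$ and the boundary condition.
\end{theorem}

\begin{remark}
For a single index, Theorem \ref{main} is the planar Ivrii conjecture. We claim no novelty for that case. We do not use \cite{plane} and have not compared the two proofs. Refraction at straight segments and higher dimensions are not covered here.
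\end{remark}

Refraction brings cancellations that real mirrors do not have.

\begin{example}\label{lens}
Let the index equal $1$, $2$, $\frac12$, $1$ in the regions $|x|<1$, $1<|x|<2$, $2<|x|<4$, $|x|>4$. A ray aimed at distance less than $1$ from the centre leaves along its original line after six refractions; see (\ref{circ}).
\end{example}

To state the underlying result, take a ray and add curves $\G_0\ni x_0$, $\G_k\ni x_k$ transverse to the end edges. Allow all the $\G_j$ to be germs of real \emph{formal} regular curves. The ray then belongs to a formal two-parameter family of rays with vertices on $\G_0,\dots,\G_k$, which we call a \emph{chain}. Let $s_j$ be a parameter on $\G_j$, viewed as a function on the chain. We always assume that \emph{no refracting germ is straight}. A germ is \emph{transcendental} if it lies in no algebraic curve.

\begin{theorem}\label{image}
If $\G_0$ is transcendental, then $ds_0\wedge ds_k\not\equiv0$.
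\end{theorem}

\subsection{Plan of the proof and structure of the paper}

As in \cite{gk,alg}, the basic fact is that a ray becomes two-valued when it touches a mirror. We record this branching by square classes in function fields and show that it cannot cancel.

\medskip
Step 1 (Section 2). \emph{Reflection in a curve other than a line or a conic preserves no algebraic family of lines.} This is the solution of Bolotin's conjecture \cite{bm,bol}. We add the refinements needed for refraction, cubics and quartics.

\medskip
Step 2 (Section 3). \emph{Conics.} We group them into confocal blocks. Each block is either removable or increases the degree of a suitable image of a branch curve.

\medskip
Step 3 (Section 4). \emph{Algebraic chains.} We find all quadratic extensions of the field of the last line inside the field of the chain. It follows that a chain that cannot be simplified is not a collineation.

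\medskip
Step 4 (Section 5). \emph{Transcendental chains.} A counterexample yields an algebraic dependence between jets of different curves. A tangency turns it into an algebraic differential equation preserved by a reflection, which we rule out.

\medskip
Theorems \ref{main} and \ref{weyl} are deduced in Section 6.

\section{Preliminaries}

\subsection{The fields of a chain}

All data of a chain lie in the fraction field $K$ of complex power series in two variables. We work inside its algebraic closure. Choose Cartesian coordinates in which no edge or tangent is vertical. Write $x_j=(X_j,Y_j)$, and let $v_j=\{Y=m_jX+\beta_j\}$ be the line $x_jx_{j+1}$. Put $t_j^\pm=\tan\theta_j^\pm$ and
$$E_j=\cc(m_j,\beta_j),\quad F_j=\cc(X_j,Y_j,Y_j',Y_j'',\dots),\quad M_j^\pm=F_j(t_j^\pm),\quad M_j=M_j^-M_j^+ .$$
Primes denote $d/dX_j$ along $\G_j$. Thus $M_j^-=F_jE_{j-1}$, $M_j^+=F_jE_j$, and $E_j$ is a copy of the function field of the dual projective plane $\Pi$. The \emph{order} $r_j=\td F_j-1$ is zero exactly when $\G_j$ is algebraic. In that case $\G_j$ also denotes its irreducible Zariski closure. We drop the index $j$ when it is fixed.

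At a reflection $t^+=-t^-$. At a refraction
\begin{equation}\label{snell}
1+(t^+)^2=\mu\,(1+(t^-)^2),\qquad \mu=(n_j/n_{j-1})^2\ne1 .
\end{equation}
Then $M^\pm$ contain the common field $T=F((t^\pm)^2)$, and $M=M^\pm(\sqrt{\gamma^\pm})$ with $\gamma^\pm=(t^\mp)^2$. As a polynomial in $t^\pm$, the element $\gamma^\pm$ has two constant roots $t_c,-t_c$ with $t_c^2\in\rr\setminus\{0,-1\}$.

We use three standard facts.

\begin{itemize}
\item[(F1)] If $\G$ is algebraic of degree $d$, then $M^\pm/E$ has degree $d$ and Galois group $S_d$ (uniform position).
\item[(F2)] If $\G$ is transcendental, then $E$ is algebraically closed in $M^\pm$ (Bertini's irreducibility theorem).
\item[(F3)] If a subfield $L\subset L'$ is stable under a derivation of $L'$, then $L$ and the constants of $L'$ are linearly disjoint over the constants of $L$.
\end{itemize}

\subsection{Square classes and symmetric traces}

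A \emph{class} of a field $V$ is an element of $V^*/V^{*2}$. Equality of classes is written $\equiv$. For $V\subset W$, let $Q(V,W)$ be the group of classes of $V$ that become squares in $W$.

On lines $\xi X+\eta Y=\zeta$ consider the form $N=\xi^2+\eta^2$. It vanishes on the two isotropic pencils. A \emph{curve in $\Pi$} will be reduced, possibly empty, and will contain neither of these pencils. A class of $E$ is represented by a square-free form of even degree. Its zero set without the isotropic pencils is the \emph{branch curve} of the class.

Let $\G$ be neither a line nor a conic, and let $x$ be its generic point. The \emph{trace} $\tr C$ of a curve $C\subset\Pi$ is the set of values $t\in\mathbb P^1(\overline F)\setminus\{0\}$ of the non-tangent lines of $C$ through $x$. It is non-empty if $C$ is. For $\delta\in F(t)$, let $\odd\delta$ be the set of $t\neq0,\pm i$ where $\delta$ has odd order. The pencil through $x$ is transverse to $C$ at the points of the trace. Hence for $\delta\in E$ the set $\odd\delta$ is the trace of the branch curve. A set is \emph{symmetric} if it is invariant under $t\mapsto-t$.

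If $\G$ is algebraic, let $\Delta_\G$ be the class of the discriminant of $M^\pm/E$. Its branch curve consists of the dual curve $\G^*$, of degree at least three, and possibly some pencils.

\begin{theorem}[Bialy--Mironov \cite{bm}, Glutsyuk \cite{bol}]\label{bmg}
Let $\Psi$ be a real form on $\Pi$. Suppose that $\Psi^2/N^{\deg\Psi}$ is non-constant and invariant under reflection of lines in a non-linear real-analytic arc. Then the arc lies in a conic.
\end{theorem}

For a quartic $\G$, a tangent line has two further intersection points. Suppose one of them is a rational function $f(y)$ of the tangency point $y$. Then we call the set of tangents at the points of $f^{-1}(x)$ a \emph{half} of $\tr\G^*$.

\begin{lemma}\label{sym}
Let $\G$ be a real formal germ that is neither a line nor a conic.

(a) If $\tr C=-\tr C'$, then $C$ and $C'$ are empty.

(b) Let $\G$ be algebraic and $C$ be real. If $\tr C$ is symmetric outside $\{\pm t_c\}$, where $t_c^2\in\rr\setminus\{0,-1\}$, then $C$ is empty.

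(c) Let $\G$ be a quartic, $H$ a half, and $\G^*\not\subset C$. Then $\tr C\cup H$ is not symmetric.
\end{lemma}

\begin{proof}
(a) Otherwise multiply the equations of $C$, $C'$ and their conjugates to get a real form $\Psi$. Its zero divisor on the pencil is symmetric, so $\Psi^2/N^{\deg\Psi}$ is invariant under reflection. For algebraic $\G$ this contradicts Theorem \ref{bmg}.

Let $\G$ be transcendental. A non-constant function on a pencil has finitely many symmetry axes, so $\G$ satisfies an irreducible equation $P(X,Y,Y')=0$. Its real points are Zariski dense, since its real function field is formally real. The real solutions through generic real points have the same invariant, so they are conics or lines. The differential equation of conics therefore holds identically on $\{P=0\}$, and hence on $\G$. This is a contradiction.

For (b) and (c), let $P$ be rational homogeneous coordinates of the tangent at $x$. Any other line through $x$ is $[dP+\eta P]$ for a unique differential $\eta$. If $\phi$ is the angle of the tangent, then
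\begin{equation}\label{eta}
\eta=\eta_0+d\phi/t,\qquad \eta_0=-\tfrac12\,d\log N(P).
\end{equation}
The sum of the $\eta$ over a symmetric set is an integer multiple of $\eta_0$. For $C=\{\Psi=0\}\not\supset\G^*$, the sum over $\tr C$ is $-d\log\Psi(P)$, by Vieta's formula for $\Psi(P+\varepsilon P')$. For $C=\G^*$ write $\nabla\Psi(P)=a\,P\times P'$ and $w=\det(P,P',P'')$. Then
$$\Psi(P+\varepsilon P')=-\tfrac12aw\,\varepsilon^2\Bigl(1+\varepsilon\Bigl(\frac{a'}a+\frac{w'}{3w}\Bigr)+\dots\Bigr),$$
so the sum is $-d\log a-\frac13d\log w$.

(b) By (a), we may assume that exactly one of $\pm t_c$ lies in the trace. Then $t_c$ is real, since $C$ is. The sums above show that $d\phi/t_c$ has rational residues. But $d\phi=\frac1{2i}d\log e^{2i\phi}$ has non-zero imaginary residues.

(c) If the set is symmetric, the sum of the $\eta$ over $H$ has simple poles with residues in $\frac12\zz$. Suppose that $f$ has a fixed point on the normalization. In suitable projective coordinates the branch there is $(s^p,s^q+\dots)$ with $p<q\in\{3,4\}$. We have $f(s)=\lambda s+\dots$, where $\lambda\ne1$ and $p\lambda^q-q\lambda^p+q-p=0$. By B\'ezout's theorem no other branch has the same tangent. So only the local inverse $y$ of $f$ contributes a pole. In terms of the slope $m$ of the tangent, $\eta=dm(x)/(m(y)-m(x))$. Its residue is
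$$\frac{q-p}{\lambda^{p-q}-1}.$$
This equals $-8/3$ for $(p,q)=(1,3)$ and $-1/3$ for $(2,3)$. It is non-real for $(1,4)$ and $(3,4)$. For $(2,4)$ we have $\lambda=-1$, and the pole is not simple.

Thus $f$ has no fixed point, so the genus $g$ is positive. Let $f'$ give the other residual point. Then $\deg f+\deg f'=\deg\G^*-2$, and $3g+3\le\deg\G^*\le2g+6$ by Pl\"ucker's formula. If $g\geq2$, both maps have degree one, which is impossible. If $g=1$, then $f$ is a translation, and $2y+f(y)+f'(y)=\mathrm{const}$ gives $\deg f'=9$. This is also impossible.
\end{proof}

\begin{lemma}\label{cubic}
Let $\G$ be a real irreducible cubic, and view $\Delta_\G$ as an element of $F(t)$. The norm of $\Delta_\G(-t)$ to $E$ is not a square.
\end{lemma}

\begin{proof}
The number of smooth flexes is $9$, $3$ or $1$, so one is real. In projective coordinates centred there, $\G$ is $Y=X^3+\dots$. Write the slope of a line through $x$ as $\kappa X^2$, and take the $X$-adic valuation on $F(\kappa)$. It has residue field $\cc(\kappa)$. On $E$ its residue field is $\cc(j)$, where $j=\beta^2/m^3=(1-\kappa)^2/\kappa^3$. The residue degree is three, so norms of units commute with reduction.

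The leading term of $\Delta_\G$ is $X^6(\kappa-3)^2(4\kappa-3)$. The residue of $\eta$ is $6/(\kappa-3)$. The residue of $\eta_0$ is $-2$ if the flex tangent is the line at infinity, and $0$ otherwise. By (\ref{eta}), reflection reduces to $\kappa\mapsto3\kappa/(2\kappa-3)$ or $\kappa\mapsto6-\kappa$ respectively. So $\Delta_\G(-t)$ reduces to the class of $(2\kappa+3)(2\kappa-3)$ or of $21-4\kappa$. Its norm has odd order at $j(3/2)$ or at $j(21/4)$.
\end{proof}

\subsection{Two lemmas on square roots}

\begin{lemma}\label{quad}
Let $V\subset W$, and let $\gamma\in V$ be a non-square in $W$. Let $\Delta\in V(\sqrt\gamma)$ be a square in $W(\sqrt\gamma)$. Then its norm $\delta$ lies in $Q(V,W)$, and one of the following holds:

(i) $\delta\equiv1$, and $\Delta$ is equivalent to an element of $Q(V,W)$;

(ii) $\delta\not\equiv1$, and some $\delta'\in Q(V(\sqrt\delta),W)$ has norm $\equiv\gamma$ in $V$.
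\end{lemma}

\begin{proof}
Write $\sqrt\Delta=a+b\sqrt\gamma$ with $a,b\in W$. Then $a^2+\gamma b^2$ and $ab$ lie in $V$, and $\delta=(a^2-\gamma b^2)^2$. If $\delta\equiv1$, then $a^2,b^2\in V$, and $\Delta\equiv a^2$ (or $\Delta\equiv b^2$ when $a=0$). Otherwise take $\delta'=a^2$. Its conjugate is $\gamma b^2$.
\end{proof}

\begin{lemma}\label{desc}
Let $M/V$ have degree $d\ge3$ and normal closure $\widetilde M$. Let $V=W_0\subset\dots\subset W_m=W$ be finite extensions with $\Gal(\widetilde MW/W)=S_d$. Suppose that for each $i$ either $[W_{i+1}:W_i]\le2$, or $W_{i+1}\widetilde M/W_i\widetilde M$ has no quadratic subextension. Then $Q(M,WM)$ is the image of $Q(V,W)$.
\end{lemma}

\begin{proof}
Let $\Delta\in Q(M,WM)$. Its conjugates $\Delta_1,\dots,\Delta_d$ are squares in $W\widetilde M$. We show by descending induction that all products $\Delta_a\Delta_b$ are squares in $W_i\widetilde M$. Only a step $W_{i+1}=W_i(\sqrt\varepsilon)$ needs an argument. There each product is equivalent to $1$ or $\varepsilon$. The group $S_d$ fixes $\varepsilon$, so the answer is the same for all pairs $a\ne b$. It is $1$, because $\Delta_1\Delta_2\cdot\Delta_2\Delta_3\cdot\Delta_3\Delta_1$ is a square.

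Thus $L=\widetilde M(\sqrt\Delta)$ is Galois over $V$ and lies in $W\widetilde M$. Hence $Z=L\cap W$ has degree at most two over $V$, and $\sqrt\Delta\in L\cap WM=ZM$.
\end{proof}

\section{Words of conics}

\subsection{Blocks}

The sequence of inner vertices of a chain is called its \emph{word}. A reflection, or a refraction at a circle, is one \emph{step} from $E_{j-1}$ to $E_j$. A refraction at a non-circular conic consists of two steps, from $E_{j-1}$ to $T_j$ and from $T_j$ to $E_j$. A \emph{block} is a maximal sequence of consecutive steps at confocal conics that has no field $T_j$ in its interior. Its \emph{field} is generated by its lines and vertices. Each of its two \emph{end fields} is of type $E$ or $T$.

\medskip
\emph{Non-circular blocks.} The confocal family has dual equations $N(I-\lambda)=0$, where $I$ is a rational function on $\Pi$. The conics occurring in the block are its \emph{walls}. We recall the classical separation of variables. Parametrize a wall as $x(u)=(a\cos u,b\sin u)$ or $(c^2-u^2,2cu)$, with complex constants allowed. For a line through $x(u)$ with unit vector $e$, put $J=x'\wedge e$ and $q=x'\cdot e$. Then
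\begin{equation}\label{sep}
J^2=I-\lambda=R\sin^2\theta,\qquad q^2=U(u)-I,\qquad R=U(u)-\lambda .
\end{equation}
Here $U=(b^2-a^2)\cos^2u$ or $U=4u^2$ is the same for all walls.

The two intersection points of an oriented line with a wall have opposite values of $J$. Fix square roots $J_\lambda$, and let $B_\lambda$ be reflection at the point with value $J_\lambda$. Changing the sign of $J_\lambda$ inverts $B_\lambda$. The generic level of $I$ in the space of oriented lines is an elliptic curve, or $\cc^*$ for parabolas. The maps $B_\lambda$ preserve its invariant differential $du/q$, which is the area form divided by $2\,dI$, up to sign. So they are commuting translations. They have infinite order, as one sees near tangency. For the same reason, $B_{\lambda'}$ acts on the coordinates $(u,q)$ of any wall exactly as on those of its own wall (Ivory's correspondence).

Write $B_\lambda^{\pm1/2}v$ for the vertex of $v$ with value $\pm J_\lambda$. The block acts as $\prod B_\lambda^{\nu_\lambda}$ with $\nu_\lambda\in\frac12\zz$. Its field is obtained from either end field by adjoining square roots of the \emph{wall classes} $N(I-\lambda)$. At an end of type $T$ we read $N$ as $R(1+t^2)$.

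\medskip
\emph{Circular blocks.} Put the centre at the origin. Let $A=n\,x\wedge e$, $P=n\,x\cdot e$, $\rho=n|x|$, so that $P^2=\rho^2-A^2$. The function $A$ is conserved; put $I=A^2$. The \emph{wall classes} are $N(I-\rho^2)$, for the values $\rho$ occurring on either side of a vertex. Their square roots again generate the field of the block. Let $z$ be the direction $e$, viewed as a complex number. Fixing square roots $P_\rho$, we get
\begin{equation}\label{circ}
z_{\rm out}=\pm z_{\rm in}\prod y_\rho^{\nu_\rho},\qquad y_\rho=(P_\rho+iA)/\rho,
\end{equation}
where the $\nu_\rho$ are integers with even sum.

\medskip
A block is \emph{trivial} if all its exponents $\nu$ vanish. An algebraic word is \emph{reduced} if it has no straight germs and no trivial blocks.

\begin{lemma}\label{reduce}
If the word of a chain is algebraic and not reduced, there is a shorter chain with the same $\G_0$ and the same functions $s_0,s_k$.
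\end{lemma}

\begin{proof}
A straight mirror is removed by unfolding.

The optical length of an edge (its length times its index) is the increment of $P$ along it. In a trivial circular block the contributions of the vertices cancel. The outgoing line is the image of the incoming one under a homothety that preserves $A$ and $P$. Apply the inverse homothety to the rest of the chain, rescale its indices, and erase the block. The new edge has the optical length of the path it replaces, which is positive.

For a path with reflections only, put $S=\sum x\cdot(e_{\rm in}-e_{\rm out})$ over its inner vertices. Its length is $S+x_{\rm end}\cdot e_{\rm end}-x_{\rm start}\cdot e_{\rm start}$. On a word in the $B_\lambda$ acting trivially we have $dS=0$. Changing the sign of $J_\lambda$ fixes the constant $S$ of the commutator $[B_\lambda,B_{\lambda'}]$. It also replaces this commutator by a conjugate of its inverse. So $S=0$ on commutators, and hence on all words with zero exponents.

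A trivial non-circular block with ends of type $E$ can therefore be erased, leaving an edge of positive length. One with ends of type $T$ would be a closed path of length zero, which is impossible.
\end{proof}

\subsection{Growth of degree}

The field $T$ is the function field of $\G\times\mathbb P^1$. Define the \emph{degree} of a curve on this surface as twice the degree of its projection to $\G$. An irreducible curve at an end of a block is \emph{good} for the block if $I$ is non-constant on it, its degree is at least two, and it is not the section $t=\infty$ of $T$. We record three facts.

\begin{itemize}
\item The field of the block is unramified over a good curve.
\item Every irreducible curve of degree greater than two is good.
\item A wall curve $\{I=\lambda\}$ or $\{I=\rho^2\}$ of a block is good for an adjacent block.
\end{itemize}
At an end of type $E$, the last fact holds because a conic determines its confocal family. At an end of type $T$, it holds because the integral $I'$ of the next block satisfies
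\begin{equation}\label{next}
\mu(I'-\lambda)=I-\lambda+(\mu-1)R .
\end{equation}

Put $\Bbbk=\cc(I)$. A curve $C$ on which $I$ varies is a Galois orbit of $\overline\Bbbk$-points of the generic level of $I$. A \emph{sheet} over $C$ is a valuation of the field of the block lying over $C$. It is given by such a point together with a choice of the square roots. Its \emph{image} is its restriction to the other end field.

\begin{lemma}\label{grow}
Consider a non-trivial block.

(a) Every good curve at its left end has a sheet whose image is good for this block and for the next one, if there is one.

(b) If a class $\delta$ of the left end field has odd order along a good curve, then two sheets with a common such image give $\delta$ orders of different parity.
\end{lemma}

\begin{proof}
\emph{Circular blocks.} Take a pole of $A$ on the curve, normalized by $\ord A=-1$. We may choose each $\ord y_\rho=\pm1$ freely. So on some sheet $|\ord z_{\rm out}|=|\ord z_{\rm in}|+\sum|\nu_\rho|\ge2$. Say $\ord z_{\rm out}=h\geq2$. The affine coordinates $Az$, $z^2$ of the outgoing line then have orders $h-1$ and $2h$. Their ratio exceeds two, so the image has degree at least three.

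For (b), consider all curves with varying $I$ along which $\delta$ has odd order, and choose the pole with the largest $|\ord z_{\rm in}|$. Keep the image and change all signs. The new sheet starts from a curve with a still larger $|\ord z_{\rm in}|$, so $\delta$ has even order there.

\emph{One non-circular wall.} A point of a good curve determines a billiard trajectory $(x_i)_{i\in\zz}$ in the wall. It is defined over a finite extension $\Bbbk_*$ of $\Bbbk$, which we take minimal. Identify the wall with $\mathbb P^1$, and let $d_i$ be the degree of $x_i$ as a function in $\Bbbk_*$. We claim that
\begin{equation}\label{convex}
d_{i-1}+d_{i+1}\geq2d_i,\qquad (d_{i-1},d_i,d_{i+1})\neq(1,1,1).
\end{equation}
The points $x_{i\pm1}$ are the roots of a quadratic whose coefficients have degree two in $x_i$ and one in $I$. For a central conic they have no common zero, since no complex focus or circular point lies on the wall. Gauss's lemma gives $d_{i-1}+d_{i+1}=2d_i+[\Bbbk_*:\Bbbk]$. For the parabola $(x,x^2)$ one has
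$$x_{i-1}+x_{i+1}=(4/\varepsilon-2)x_i,\qquad x_{i-1}x_{i+1}=x_i^2+1-1/\varepsilon,$$
with $\varepsilon$ affine in $I$. These formulas give the inequality for the pole orders at each place. At a zero of $\varepsilon$, either it is strict or some $x_{i\pm1}$ has a multiple pole. This proves (\ref{convex}).

Place the vertices at the integers and the chords at the half-integers. Let $f$ be the convex piecewise linear function with $f(i)=2d_i$. Call a position $c$ a \emph{centre} if some element of $\Gal(\overline\Bbbk/\Bbbk)$ sends each $x_i$ to $x_{2c-i}$. A centre is a minimum point of $f$. There is at most one, since two would make the trajectory periodic. At any other position $c$, the vertex or chord generates $\Bbbk_*$, and it traces a curve of degree $f(c)$. That curve is not the section $t=\infty$.

Let $c_0$ be the starting position. We wish to move by a prescribed distance, in a direction of our choice.
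\begin{itemize}
\item If $c_0$ is a centre, the starting curve has degree $f(c_0)/2$. The degree at least doubles in either direction.
\item Otherwise, if $f$ is not constant near $c_0$, move in a direction where it increases. We meet no centre, and the degree increases.
\item Otherwise move in a direction without a centre. The degree does not decrease.
\end{itemize}
By (\ref{convex}), the new degree exceeds two with one exception. This is a move by $\frac12$ from a chord $x_0x_1$ that is not a centre, with $d_0=d_1=1$. Then both vertices trace good curves of degree two. Suppose $I'$ were constant on both. By (\ref{next}), $R(x_0)-R(x_1)$ would be constant. Since $x_1$ is a M\"obius function of $x_0$, it would be the image of $x_0$ under a symmetry of the conic. The chord would then be a centre, contrary to assumption. So one of the two curves is good for the next block.

\emph{Several walls.} The $B_\lambda$ commute and their signs are independent, so we treat the walls with $\nu_\lambda\neq0$ one at a time. If the block starts at a vertex, take its wall first. If it ends at a vertex, take its wall last. If it starts and ends at vertices of the same wall, perform all moves on vertices, using Ivory's correspondence, which preserves degrees. The exceptional move can only be the last one. This proves (a).

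For (b), let this sheet lead from a point $p$, where $\delta$ has odd order, to $p'$. Let $B^\nu$ be its last move. Put $p_i=B^{2\nu i}p$ and $p_i'=B^{2\nu i}p'$ for $i\ge0$. There are sheets from both $p_i$ and $p_{i+1}$ to $p_i'$. For $i\ge1$ the point $p'_i$ lies further along the chosen direction, so its curve has degree greater than two. The $p_i$ form an infinite set, and $\delta$ has finitely many zeros and poles. So its parity changes between some $p_i$ and $p_{i+1}$.
\end{proof}

\subsection{Square classes along a word of conics}

\begin{proposition}\label{conic}
Consider a non-empty sequence of consecutive non-trivial blocks, with end fields $V$, $V'$. Let $W$ be the compositum of their fields.

(a) If $\delta\in V$ has odd order along a good curve, then $\delta$ is not equivalent in $W$ to any class of $V'$.

(b) $Q(V',W)$ is generated by the wall classes of the last block.
\end{proposition}

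\begin{proof}
We use induction on the number of blocks. We also prove that every good curve at the left end has an unramified extension to $W$. Let $W_1$ be the field of the first block, $V_1$ its right end field, and $W_2$ the compositum of the remaining fields ($W_2=V_1$ if there are none).

A non-trivial product of wall classes of the first block has odd order along a curve that is good for the second. By induction it is not a square in $W_2$. So $W=W_1\otimes_{V_1}W_2$. Any two valuations of $W_1$, $W_2$ that agree on $V_1$ therefore have a common extension. Lemma \ref{grow}(a) now gives the unramified extension.

For (a), take the two sheets of Lemma \ref{grow}(b). Combine both with the same unramified extension of their image to $W_2$. The two resulting valuations give $\delta$ different parities, and give any element of $W_2$ the same parity.

For (b), let there be at least two blocks. An element of $Q(V',W)$ is equivalent in $W_2$ to a product of wall classes of the first block. By (a) for the remaining blocks, this product is trivial. So the element lies in $Q(V',W_2)$.
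\end{proof}

\section{Algebraic words}

Consider a reduced word with vertices $1,\dots,l$. A vertex $j$ is \emph{large} if $\deg\G_j\geq3$; then we write $\Delta_j=\Delta_{\G_j}$. A large vertex is \emph{repeated} if $j>1$ and $\G_{j-1}=\G_j$. A class of $E_j$ is \emph{admissible} if its branch curve is real and non-empty.

Let $\delta_0\in E_0$ be either $1$ or an admissible class whose branch curve has a component of degree at least three. Put
$$K_j=E_0(\sqrt{\delta_0})M_1\cdots M_j,\qquad Q_j^-=Q(M_j^-,K_{j-1}M_j^-),\qquad Q_j^+=Q(M_j^+,K_j).$$

\begin{proposition}\label{alg}
(a) If $\G_l$ is a conic, $Q(E_l,K_l)$ is generated by the wall classes of the last block. If $l$ is large, this group is trivial.

For large $l$ the following also hold.

(b) If $l>1$ or $\delta_0=1$, the points of $v_{l-1}\cap\G_l$ have the full symmetric Galois group over $K_{l-1}$. Here $x_{l-1}$ is omitted if $l$ is repeated.

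(c) Each non-trivial element of $Q_l^-$ comes from an admissible class of $E_{l-1}$. If $l$ is repeated, then $Q_l^-\subset\{1,\Delta_l\}$.

(d) At a reflection $Q_l^+=Q_l^-$. At a refraction $Q_l^+=\{1,\gamma^+\}$.

(e) Let $l$ be not repeated, $1\not\equiv\delta\in Q_l^-$, and $\delta'\in Q(M_l^-(\sqrt\delta),K_{l-1}M_l^-)$. Then the norm of $\delta'$ to $M_l^-$ comes from a class of $E_{l-1}$.
\end{proposition}

\begin{proof}
We use induction on $l$, for all reduced words and all $\delta_0$. Reversing a reduced word, or cutting it next to a large vertex, gives reduced words. By Lemma \ref{sym}(a), statements (c) and (d) imply:
\begin{equation}\label{dagger}
\text{if $\delta\in Q_l^+$ and $\odd\delta$ is a trace in the variable $t^+$, then $\delta\equiv1$.}
\end{equation}
For large $l$ this gives (a), since $M_l^+/E_l$ has no quadratic subextension.

Let $\G_l$ be a conic. If there are no large vertices, (a) is Proposition \ref{conic}. Otherwise let $i$ be the last large vertex. Then $K_i/E_i$ has no quadratic subextension, so it is linearly disjoint from every Galois extension of $2$-power degree. Hence a class of $Q(E_l,K_l)$ is already a square in $M_{i+1}\cdots M_l$, and Proposition \ref{conic}(b) applies.

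From now on $\G=\G_l$ has degree $d\geq3$. If $l=1$, then (b), (c), (e) are immediate. So let $l>1$ in the proofs of these three statements.

\medskip
\emph{Proof of (b).} Put $V=M_{l-1}^+$ if $l$ is repeated, and $V=E_{l-1}$ otherwise. The extension $V(x_l)/V$ has full symmetric group and discriminant $\Delta_l$. This class is not a square in $K_{l-1}$, by (\ref{dagger}) or (a) for $l-1$.

Build $K_{l-1}$ from $V$ by going backwards along the word. Adjoin the vertices and the slopes one at a time, and finally $\sqrt{\delta_0}$. Every step has degree at most two, except possibly the adjunction of a large vertex $x_i$ to $W'=E_iM_{i+1}\cdots M_{l-1}$. By (b) for the reversed word $l-1,\dots,i$, such a step has full symmetric group, with discriminant $\Delta_i$.

The class $\Delta_l$ is not a square in $W'(\sqrt{\Delta_i})$. This follows from (\ref{dagger}) or (a) for the word $i+1,\dots,l-1$ with $\delta_0=\Delta_i$. If that word is empty, it follows from $\G_i\neq\G_l$. Every non-trivial Galois subextension of an extension with symmetric group contains the square root of the discriminant. So the normal closures of each step and of $V(x_l)$ are linearly disjoint. This proves (b), and it verifies the hypothesis on the tower in Lemma \ref{desc}.

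\medskip
\emph{Proof of (c) and (e) when $l$ is not repeated.} Lemma \ref{desc} and (a) for $l-1$ give (c). For (e), represent $\delta$ by an element of $Q(E_{l-1},K_{l-1})$ and adjoin $\sqrt\delta$ to the whole tower. The groups of the steps of degree at least three still contain the alternating groups, so these steps have no quadratic subextensions. By Lemma \ref{desc}, $\delta'$ comes from $E_{l-1}(\sqrt\delta)$. This gives (e).

\medskip
\emph{Proof of (c) when $l$ is repeated.} Let $\Delta\in Q_l^-$. Suppose first that
\begin{equation}\label{same}
\Delta\equiv\delta\ \text{ in }V(x_l)\quad\text{for some }\delta\in Q_{l-1}^+ .
\end{equation}
For $d\geq4$ this holds by Lemma \ref{desc}.

Let $C\subset\Pi$ be irreducible. If $C$ is a pencil, its trace is one point. Otherwise a generic line of $C$ meets $\G$ transversally at $p$ moving points $y_a$, where $p=d-2$ for $C=\G^*$ and $p=d$ for other $C$. At a pair of distinct such points, $V(x_l)$ is unramified over both $V$ and $M_l^-$. So the parity of $\delta$ at $y_a$ equals that of $\Delta$ at $y_b$ whenever $a\neq b$. Unless $p=2$, the parity of $\delta$ is therefore constant on $\tr C$.

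Thus either $\odd\delta$ is a trace, or $d=4$ and $\odd\delta$ is the union of a half and the trace of a curve not containing $\G^*$. In the second case, either $\delta\equiv\gamma^+$ and $\odd\delta$ is symmetric, or $\odd\delta=-\tr C_1$ and its symmetric difference with $\tr C_1$ is symmetric. Both contradict Lemma \ref{sym}(c). So $\delta\equiv1$ by (\ref{dagger}). Then $\Delta$ is a square in $V(x_l)$, whence $\Delta\in\{1,\Delta_l\}$.

It remains to treat $d=3$ when (\ref{same}) fails. Here $V(x_l)=V(\sqrt{\Delta_\G})$, and we are in case (ii) of Lemma \ref{quad}. The norm $\delta\in Q_{l-1}^+$ of $\Delta$ is non-trivial, and
\begin{equation}\label{recip}
\Nm\delta'\equiv\Delta_\G(t^+)\ \text{ in }V\quad\text{for some }\delta'\in Q(V(\sqrt\delta),K_{l-1}).
\end{equation}
Also, $\delta$ is the product of the values of $\Delta$ at the two other points of the line. So its norm to $E_{l-1}$ is a square. In the rest of this argument $t^\pm$, $M^\pm$, $M$, $T$ refer to the vertex $l-1$.

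Suppose $l-1$ is a reflection. If it is repeated, then $\delta\equiv\Delta_\G(-t^+)$, contrary to Lemma \ref{cubic}. If it is not, then (e) and (\ref{recip}) show that $\Delta_\G(t^+)$ comes from $E_{l-2}$. This contradicts Lemma \ref{sym}(a).

Suppose $l-1$ is a refraction. Then $\delta\equiv\gamma^+$ and $V(\sqrt\delta)=M$. The class $\gamma^-$ is not in $Q_{l-1}^-$, by (c) and Lemma \ref{sym}(a). Apply Lemma \ref{quad} to $\delta'\in M^-(\sqrt{\gamma^-})$, and let $\delta''\in Q_{l-1}^-$ be its norm. Transitivity of norms gives
$$\Nm_{M^-/T}\delta''\equiv\Nm_{M^+/T}\Delta_\G(t^+).$$
Let $Z$ be the set of values $1+t^2$ with $t\in\tr\G^*$ and $-t\notin\tr\G^*$. It is finite, does not contain $0$, and is non-empty by Lemma \ref{sym}(a). Among the finite non-zero values of $1+(t^+)^2$, the right side has odd order exactly on $Z$. So $\delta''\not\equiv1$.

If $l-1$ is repeated, then $\delta''\equiv\Delta_\G(t^-)$, and (\ref{snell}) gives $Z=\mu Z$, which is impossible. If it is not repeated, Lemma \ref{quad}(ii) and (e) show that $\gamma^-$ comes from $E_{l-2}$. This contradicts Lemma \ref{sym}(a), and (c) is proved.

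\medskip
\emph{Proof of (d).} Only a refraction needs an argument. By (c) and Lemma \ref{sym}(a), no non-trivial class in $Q_l^-$ has a symmetric odd set. In particular $\gamma^-\notin Q_l^-$. Apply Lemma \ref{quad} to $\Delta\in Q_l^+$, viewed in $M_l=M_l^-(\sqrt{\gamma^-})$. Its norm lies in $T$, so it is trivial in $Q_l^-$. Hence $\Delta\equiv\delta$ in $M_l$ for some $\delta\in Q_l^-$.

The automorphism $t^-\mapsto-t^-$ of $M_l$ fixes $\Delta$. So $\delta(t^-)\delta(-t^-)$ is equivalent to $1$ or $\gamma^-$ in $M_l^-$. By Lemma \ref{sym}(b), $\delta\equiv1$. Thus $\Delta$ is a square in $M_l=M_l^+(\sqrt{\gamma^+})$.
\end{proof}

\begin{corollary}\label{nocoll}
For a non-empty reduced word, the map $v_0\mapsto v_l$ is not a collineation.
\end{corollary}

\begin{proof}
Otherwise let $\delta_0$ be the class of a smooth real quartic in $\Pi$. It lies in $Q(E_l,K_l)$, and its branch curve there is again a smooth quartic. This contradicts Proposition \ref{alg}(a).
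\end{proof}

\section{Transcendental words. End of proof of Theorem \ref{image}}

\subsection{A minimal counterexample}

Take a counterexample with the least $k$. Clearly $k\geq2$. By minimality,
\begin{equation}\label{nonpar}
ds_i\wedge ds_j\neq0\quad\text{if $\G_i$ is transcendental, $j\neq i$, and $\{i,j\}\neq\{0,k\}$.}
\end{equation}
Let $\mathcal D$ be the $K$-span of the two partial derivations of $K$. The coordinates of any line $v_j$ give a basis $\de_m,\de_\beta$ of $\mathcal D$. The derivation $\xi_j=\de_m-X_j\de_\beta$ rotates an adjacent line about $x_j$ and kills $F_j$.

A derivation $\de$ turns a line about its \emph{characteristic point}, with abscissa $c=-\de\beta/\de m$, possibly infinite. For a line through $(X,Y)\in\G$,
\begin{equation}\label{char}
\de m=\frac{m-Y'}{c-X}\,\de X .
\end{equation}
Differentiating Snell's law gives the mirror equation
\begin{equation}\label{mirror}
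\frac1{c^+-X}=\frac\alpha{c^--X}+\alpha'Y'',
\end{equation}
where $\alpha,\alpha'$ are non-zero functions of the slopes. The identity $ds_0\wedge ds_k=0$ says that the composition of these M\"obius maps sends $X_0$ to $X_k$.

Let $W=M_1\cdots M_{k-1}$, and let $\Phi$ be the map $v_0\mapsto v_{k-1}$. All derivatives of $\Phi$ lie in $W$. It sends the pencil through $x_0$ to a pencil, so
$$\det\bigl(D\Phi(u),D^2\Phi(u,u)\bigr)=0\quad\text{for }u=(1,-X_0).$$
If $X_0$ is transcendental over $W$, this holds for all $u$. Then $\Phi$ sends lines of $\Pi$ to lines, so it is a collineation.

This happens if all inner germs are algebraic. But then the word is reduced, by Lemma \ref{reduce} and minimality, and Corollary \ref{nocoll} is violated. So \emph{some inner germ is transcendental.}

In the space of K\"ahler differentials $\Omega_{K/\cc}$, let $\nn_j$ be the span of the forms
$$\omega_j^{(i)}=dY_j^{(i)}-Y_j^{(i+1)}dX_j,\qquad i\ge0 .$$
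The forms with $i<r_j$ are a basis. All of them vanish on $\mathcal D$. For $D\in\mathcal D$ the Lie derivative is $L_D\omega_j^{(i)}=(DX_j)\,\omega_j^{(i+1)}$. The differentials of elements of $M_j$ are spanned by $\nn_j$ and the forms $dm,d\beta$ of either adjacent line. So the field generated by $F_i,\dots,F_j$ and the adjacent lines has transcendence degree $2+\dim(\nn_i+\dots+\nn_j)$.

\begin{lemma}\label{dep}
We may assume that all $r_j$ are finite. There are transcendental vertices $e<g<f$ with the following properties. The sum $\nn_e+\dots+\nn_f$ is not direct, it becomes direct when either end is omitted, and all vertices between $e$ and $g$ are algebraic.
\end{lemma}

\begin{proof}
Differentiate the identity given by (\ref{mirror}), and project along $dm_0,d\beta_0$ to the annihilator of $\mathcal D$. We get a relation $\sum\eta_i=0$ with $\eta_i\in\nn_i$. For inner $j$, the coefficient of $\omega_j^{(2)}$ is non-zero, because $ds_0\wedge ds_j\neq0$.

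Suppose $r_j=\infty$. For $i\neq j$, divide the relation by a non-zero coefficient of $\eta_i$ and apply $L_{\xi_i}$. This shortens $\eta_i$. By (\ref{nonpar}) it raises the top order in $\eta_j$, which therefore stays non-zero. Repeating this eliminates every term except $\eta_j$, a contradiction.

So the inner orders are finite. If $X_0$ is algebraic over $W$, so are $F_0$ and $F_k$. Otherwise $\Phi$ is a collineation, and we replace $\G_0$ by an exponential germ and $\G_k$ by its image.

Since $X_0\in W(X_k)$, we have $0\neq\nn_0\subset\nn_1+\dots+\nn_k$. Choose a shortest interval $[e,f]$ whose sum is not direct. Its ends are transcendental. Suppose no vertex between them is. Then $\nn_e\cap\nn_f\neq0$ and $\{e,f\}\neq\{0,k\}$. By (\ref{nonpar}), a multiple of $\xi_e$ acts on $F_f$ as $d/dX_f$, whose constants are $\cc$. By (F3), $F_e$ and $F_f$ are linearly disjoint, so $\nn_e\cap\nn_f=0$. This is a contradiction. Let $g$ be the first transcendental vertex after $e$.
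\end{proof}

\subsection{Tangency at the last vertex}

Put $B=M_{e+1}\cdots M_{f-1}$, $L=BF_f$, $L'=F_eL$, and $t=t_f^-$. The $t$-adic valuation $w$ of $M_f^-=F_f(t)$ is trivial on $E_{f-1}$, because the dual of $\G_f$ is transcendental. By Lemma \ref{dep} and (F2), $B$ and $M_f^-$ are linearly disjoint over $E_{f-1}$. So $w$ extends to $L$, trivially on $B$ and with uniformizer $t$. We write $\oo$ for valuation rings and use bars for residues.

The derivations $\de_t$ and $\de=\de/\de X_f$ (at fixed $t$) preserve $\oo$. The Jacobian of $(m_e,\beta_e)$ with respect to $(X_f,t)$ is $t$ times a unit, and $\de(m_e,\beta_e)$ has non-zero residue. Indeed, this holds for $v_{f-1}$, and the Jacobian matrix of $v_{f-1}\mapsto v_e$ has entries in $B$.

\begin{lemma}\label{tang}
The field $F_e$ is algebraic over $L$, and $r_e\le r_f$. For every extension of $w$ to $L'$, the point $\bar x_e$ is the characteristic point of $\bar v_e$ under $\de$.
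\end{lemma}

\begin{proof}
If $X_e$ is transcendental over $L$, take the Gauss extension of $w$ to $L(X_e)$. Otherwise $L'/L$ is finite, and we take any extension to $L'$. After a projective change of the coordinates used for $x_e$ and $v_e$, we may assume $w(X_e)\geq0$. Put $D=\xi_e$. Then $tD$ is an $\oo$-combination of $\de_t$ and $\de$, and $tD(t)$ is a unit times $\de\beta_e+X_e\de m_e$.

Suppose this last element is a unit, as it is in the Gauss case. We derive a contradiction. A multiple of $D$ preserves $\oo$ and sends a uniformizer to a unit, so $w$ is trivial on the constants of $D$. In the Gauss case, (F3) lets us extend $w$ from $L(X_e)$ to $L'$, trivially on the constants of $D$ and keeping this property. In both cases $w$ is trivial on $F_e$.

The completion of $L'$ is $\kappa((\tau))$, where $\kappa$ is the field of constants of $D$. Put $n=2w(t)/w(\tau)$. After a finite extension of $\kappa$, we may choose $\tau$ so that $D=d/dz$ with $z=\tau^n$. The ring $F_e[B]$ lies in $\oo$ and is stable under $D$. Hence it lies in $\kappa[[z]]$.

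Let $\sigma$ multiply $\tau$ by a primitive $n$-th root of unity. It fixes $F_eB$, moves $t$, and commutes with $D$. It also commutes with $D'=\de/\de X_e$ (at fixed $m_e$). Indeed, $D'$ extends continuously and commutes with $D$, so $D'\kappa\subset\kappa$ and $D'z\in\kappa$. Thus $\sigma$ commutes with $\de_m,\de_\beta$ for each line in $B$.

Extend scalars to the completion. The sum $\nn_e\oplus\dots\oplus\nn_{f-1}$ has the $\sigma$-fixed basis $\omega_j^{(i)}$. In this basis the matrix of $L_D$ has entries in $F_e[B]\subset\kappa[[z]]$. So there is a $\sigma$-fixed basis killed by $L_D$. Every $L_D$-stable subspace is spanned by $\kappa$-combinations of this basis, and is therefore $\sigma$-stable. Apply this to the non-zero intersection of the sum with $\nn_f$. We get $\nn_f\cap\sigma\nn_f\neq0$.

On the other hand $\sigma X_f\neq X_f$, since otherwise $\sigma$ would fix $F_f$ and $t$. So $F_f$ and $\sigma F_f$ are killed by non-proportional derivations. By (F3) they are linearly disjoint, and $\nn_f\cap\sigma\nn_f=0$. This is the required contradiction.

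Thus $F_e$ is algebraic over $L$, and $\bar x_e$ is the characteristic point. In particular $\nn_e\subset\nn_{e+1}\oplus\dots\oplus\nn_f$. Its projection to $\nn_f$ is injective, so $r_e\le r_f$.
\end{proof}

Work now in the residue field of $L'$, which contains $B$ and carries the derivation $\de$. For $e\le j<f$ the line $\bar v_j$ moves along a curve in $\Pi$. Let $S_j$ be its \emph{jet field}, generated by $E_j$ and all derivatives of one coordinate with respect to a non-constant one. Put
$$S^-=S_{g-1},\qquad S^+=S_g,\qquad \rho^\pm=\td S^\pm-1 .$$

\begin{lemma}\label{indep}
We have $\rho^-=\rho^+$. The field $M_g$ is algebraically independent of $S^-$ over $E_{g-1}$, and of $S^+$ over $E_g$.
\end{lemma}

\begin{proof}
By the construction of $w$, the field $B_+=E_gM_{g+1}\cdots M_{f-1}F_f$ in the residue field has transcendence degree $1+\sum_{g<j\leq f}r_j$. It is independent of $M_g$ over $E_g$, and it contains $S^+$. This proves the last assertion. In particular $x_g$ is not the characteristic point of $\bar v_g$, so $\de X_g\neq0$.

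The field $S_{f-1}=F_f$ lies in $S^+M_{g+1}\cdots M_{f-1}$, which gives $\rho^+\geq r_f$. The field $S^-M_g=S^+M_g$ has transcendence degree $1+\rho^++r_g$. So $\rho^-\geq\rho^+$, and equality gives the remaining independence.

Note that $S^-$ and $S_e$ have the same algebraic closure. If $\de\bar X_e\neq0$, then $\bar v_e$ is tangent to the curve traced by $\bar x_e$. The jets of that curve are residues of elements of $F_e$. Hence $\rho^-\leq r_e\leq r_f\leq\rho^+$.

If $\de\bar X_e=0$, then $\bar x_e$ is constant and $\td\cc(\bar x_e)=\rho^-$. By (F3) this field is independent of $F_g$. So $\td S^-M_g\geq\rho^-+1+r_g$, and again $\rho^-\le\rho^+$.
\end{proof}

\subsection{Families of curves preserved by a reflection}

Drop the index $g$ and put $\rho=\rho^\pm$. We first note that $E_g$ is algebraically closed in $M$. At a reflection this is (F2). At a refraction, failure would mean that $\gamma^+$ comes from a class of $E_g$, contrary to Lemma \ref{sym}(a).

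So at a refraction the automorphism $t^-\mapsto-t^-$ extends to $S^+M$, fixing $S^+$. It sends $S^-$ to the jet field of the mirror image of $\bar v_{g-1}$. In both cases we therefore have two moving lines related by \emph{reflection} in $\G$. Their jet fields $S,S'$ have transcendence degree $1+\rho$, and each is independent of $F(t)$ over the field of its line.

\begin{lemma}\label{fol}
The point of $\G$ is a rational function $\pi$ of its tangent line. The characteristic points of both moving lines are given by the same function $\pi$.
\end{lemma}

\begin{proof}
Let $m,m'$ be the slopes of the two lines and $c,c'$ their characteristic abscissas. Let $E$ be the field of the first line. Normalize $\de X=1$ and put $u=m-Y'$. By (F2), $SF(t)$ is the fraction field of $S\otimes_EF(t)$. The $u$-adic valuation is trivial on $E$, and it embeds $E$ in $F$ as the field of the tangent line. Extend it trivially on $S$. The residue field may be any component of $S\otimes_EF$.

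If $\bar c=X$ on every component, then $c\otimes1=1\otimes X$. So both are the same element of $E$, as claimed.

Suppose instead that $\bar c\neq X$ on some component. By (\ref{char}), $\de$ preserves the valuation ring and $\de m=O(u)$. Since $m'=Y'-u+O(u^2)$, we get $\de m'=2Y''+O(u)$. So all jets of the second curve are integral. Formula (\ref{char}) gives
\begin{equation}\label{three}
\bar c'=X,\qquad \overline{dc'/dm'}=\frac3{4Y''}.
\end{equation}
Let $\bar S'$ be the field generated by the residues of these jets.

Take Taylor series with respect to $\de$, in a variable $\varepsilon$. The increment $h(\varepsilon)$ of $m'$ solves the incidence equation between the second formal curve and $\G$. This equation has coefficients in $\bar S'F$. Its quadratic part
$$\tfrac12Y''\varepsilon^2-\varepsilon h+\frac{3}{8Y''}h^2$$
has the distinct roots $h=2Y''\varepsilon$ and $h=\frac23Y''\varepsilon$. So $h(\varepsilon)$ has coefficients in $\bar S'F$. The same then holds for the series of the first line, whence $S\subset\bar S'F$.

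It follows that $\td(\bar S'F/F)\geq\rho-1$. By (\ref{three}), $\bar S'$ contains the subfield $E(X)$ of $F$. Also $\td\bar S'\leq1+\rho$. Hence equality holds, and $X$ is algebraic over $E$.

The equality means that the jets of the second curve and their residues satisfy the same algebraic relations. So $c'$ is the same algebraic function of the second line as $X$ is of the tangent line. Differentiating this function gives $\overline{dc'/dm'}=dX/dY'=1/Y''$. This contradicts (\ref{three}). The second line is treated symmetrically.
\end{proof}

\subsection{The invariant foliation}

By Lemma \ref{fol}, $r_g=\rho=1$, and $\pi$ defines a real algebraic foliation $\mathcal F$ of $\Pi$. The germ $\G$ is dual to a generic leaf, so $\mathcal F$ has no algebraic first integral. Reflection in a curve dual to a generic leaf preserves $\mathcal F$. Logarithmic spirals do have this property, so a further argument is needed.

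Let $n=\deg\pi$. Through a generic point $x$ pass $n$ such curves, with complex direction angles $\theta_j$ and curvatures $\kappa_j\neq0$. Let $1/r(\theta)$ be the signed distance from $x$ to $\pi(v)$, where $v$ is the line through $x$ with direction $\theta$. Then $r$ is rational in $e^{i\theta}$, satisfies $r(\theta+\pi)=-r(\theta)$, and has simple poles exactly at the $\theta_j$ modulo $\pi$. The mirror equation reads
\begin{equation}\label{web}
r(\theta_j+\vartheta)-r(\theta_j-\vartheta)=2\kappa_j/\sin\vartheta .
\end{equation}
So the residue at $\theta_j$ is $\kappa_j$, and the set of poles is symmetric about each pole. Hence we may write $\theta_j=\theta_0+j\pi/n$. Then $\kappa_j$ is the derivative of $\theta_0(x)$ in the direction $\theta_j$. If $n\geq2$, the poles of (\ref{web}) at $\vartheta=\pi/n$ cancel:
$$0=\kappa_{j+1}+\kappa_{j-1}=2\kappa_j\cos(\pi/n).$$
Thus $n\leq2$.

\medskip
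Case 1): $n=2$. Put $\vartheta=\theta-\theta_0$. By (\ref{web}), the function $r-\kappa_0/\sin\vartheta+\kappa_1/\cos\vartheta$ is even about $\theta_0$ and about $\theta_1$. So it is both $\pi$-periodic and $\pi$-antiperiodic, and it vanishes.

The point $\pi(v)$ does not change as $x$ moves along $v$. So the derivative of $r$ along $v$, at fixed $\theta$, is $r^2$. Let $\de_0,\de_1$ be the unit derivatives in the directions $\theta_0,\theta_1$. Comparing the coefficients of $\cot\vartheta$ and $\tan\vartheta$ gives
$$\de_0\kappa_0=-3\kappa_0\kappa_1,\qquad \de_1\kappa_1=3\kappa_0\kappa_1 .$$
The sum of these equations says that $\theta_0$ is harmonic. So the orthogonal net of our curves is a coordinate net for a metric $\Lambda(da^2+db^2)$. The first equation becomes $\Lambda_{ab}=0$.

This Liouville net has a quadratic integral of free motion that is independent of the energy and even in each momentum. Such an integral is a quadratic form on $\Pi$, invariant under reflection in the coordinate curves. This contradicts Lemma \ref{sym}(a).

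\medskip
Case 2): $n=1$. Then $\mathcal F$ has degree one. Such a foliation is defined by a closed rational form $\varpi$ whose polar divisor has degree at most three \cite{jou}. Since there is no first integral, $\varpi$ is unique up to a constant, and its polar divisor is real. It has a non-isotropic component. Otherwise $\varpi$ would be logarithmic with two polar lines, and the leaves would be algebraic. Let $C\subset\Pi$ be the non-isotropic polar curve.

The tangent line of $\G$ pulls $\varpi$ back to a closed generator $\varpi_g$ of $\nn_g$. The second alternative in the proof of Lemma \ref{indep} would give $\mathcal F$ an algebraic first integral. So the first holds, with $r_e=1$, and $w$ identifies $F_e$ with $S_e$. Thus $\varpi$, evaluated on $\bar v_{g-1}$, is the residue of a closed generator $\varpi_e$ of $\nn_e$, defined over a finite extension of $F_e$. Write
$$\varpi_e=a\varpi_g+\zeta,\qquad \zeta\in\nn_{g+1}\oplus\dots\oplus\nn_f .$$
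Both closed forms are killed by $L_D$ for all $D\in\mathcal D$. The sum is direct, so $Da=0$ for all $D$, and $a\in\cc$.

Let $D_0$ be a non-zero derivation of $M$ over $E_g$. Extend it to kill $F_{g+1},\dots,F_f$, and then to finite extensions. It annihilates $\zeta$, preserves $B$ and kills $t_f^-$, so it descends to the residue field. Taking residues in $\varpi_e(D_0)=a\varpi_g(D_0)$, we see that the closed form $\varpi(v_{g-1})-a\varpi_g$ on $M$ vanishes on $D_0$. Since $E_g$ is algebraically closed in $M$, this form equals $\varpi'(v_g)$ for a rational form $\varpi'$ on $\Pi$.

Compare poles on the pencil through $x_g$. At a reflection, $\tr C$ is opposite to the trace of the polar curve of $\varpi'$. At a refraction, $\tr C$ is symmetric. Both contradict Lemma \ref{sym}(a). Theorem \ref{image} is proved. \qed

\section{Application: periodic rays and Weyl's law}

\begin{proof}[Proof of Theorem \ref{main}]
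Near a given ray, the map from its first line to its last line is a smooth local diffeomorphism. It is determined by the arcs, the indices and the signs in Snell's law. Countably many such maps describe all rays.

Suppose the theorem fails. Then one of these maps has a set of fixed points of positive measure, consisting of rays of the stated kind. At a density point of this set its Taylor series is the identity. Cut the corresponding periodic ray at an interior point of an edge. Take as $\G_0=\G_k$ an exponential germ crossing the edge there, and replace the arcs by their Taylor series. No refracting germ is straight, and $s_k=s_0$. This contradicts Theorem \ref{image}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
The branching billiard of the operator consists of the rays in $\Omega$ with vertices on $\de\Omega$ and with the distinct indices $\mu^{-1/2}$ and $(\lambda+2\mu)^{-1/2}$. By Vassiliev's theorem (\cite{vas}, \cite[Section 6.3]{sv}, see also \cite{cflv}), the formula holds if two sets of initial data have measure zero. The first consists of the data with a periodic branch. The second consists of the data with a \emph{dead-end} branch, which has infinitely many vertices in finite time.

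Branches tangent to the boundary start from a null set. So do branches that meet a zero of the curvature, because each vertex depends submersively on the initial line. Theorem \ref{main} now shows that the first set is null.

Along a dead-end branch the edges become short chords of a smooth curve, so $|\cos\theta_j^\pm|\to1$. By Snell's law the index is eventually constant. The tail is then a dead-end trajectory of the ordinary billiard, and these form a null set \cite[Section 1.3]{sv}. The second set is covered by preimages of this null set under countably many local diffeomorphisms, so it is null too.
\end{proof}

\end{document}
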